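\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Fut}{Fut}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\FS}{\mathrm{FS}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

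\title[Compactified moduli of extremal manifolds]{Semi-log canonical compactifications of moduli of extremal manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct projective compactifications of the moduli spaces of polarized cscK and extremal manifolds with fixed maximal torus. The boundary points are polarized semi-log canonical varieties carrying a linear system. The construction applies to relatively uniformly K-stable klt varieties of any dimension and any polarization. Every degenerating family has a unique polystable limit, and the semistable fillings are exactly those minimizing the degree of a log CM line bundle, which is ample on the compactification. The proof compares K-stability with geometric invariant theory on a moduli space of stable pairs.
\end{abstract}

\maketitle

\section{Introduction}

One would like moduli spaces of polarized varieties to be projective, with boundary points that are again polarized varieties with mild singularities. Such spaces exist for canonically polarized varieties \cite{Kol23} and for K-polystable Fano varieties \cite{Xu25}. Odaka's K-moduli conjecture \cite{Oda13} proposes K-stability as the way to extend them to all polarizations.

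For general polarizations, Fujiki--Schumacher \cite{FS90} and Dervan--Naumann \cite{DN18} built analytic moduli spaces of constant scalar curvature K\"ahler (cscK) manifolds. Hattori \cite{Hat24} explained the uniqueness of cscK limits through the degree of the Chow--Mumford (CM) line bundle, and Frey extended this to extremal metrics:

\begin{theorem}[{\cite{Fre25}}]\label{thm:frey}
Consider two fillings of a punctured polarized family, both equivariant for a maximal torus $T$. Suppose that the first has a smooth extremal special fiber, for which $T$ is still maximal. Then some twist of the first filling has CM degree at most that of the second, and equality forces the fillings to differ by a twist.
\end{theorem}

Thus a family of extremal manifolds with fixed maximal torus has at most one limit in its moduli space. This paper is about the \emph{existence} of limits.

There are two classical ways to produce them. The first is to take Chow semistable limits, using \cite{Don01,Sey17}. This gives no control of the singularities. It also excludes some K-stable klt varieties \cite{Oda12}, and the limits need not stabilize as the embedding grows \cite{WX14}. The second is to choose a divisor or a map to projective space and run the minimal model program \cite{Ale96,KX20,Bir22}. The limits are then semi-log canonical (slc), but they depend on the choice, so a different moduli problem is compactified. We obtain slc limits without choosing a divisor or a map.

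\subsection{Main results}

We work over $\C$. Let $T$ be a torus, possibly trivial. A \emph{polarized $T$-variety} is a polarized variety $(X,L)$ of dimension $n\geq1$ with a faithful action of $T$ on $X$, lifted to $L$. A \emph{family} of klt ones is a flat projective family over a reduced base of finite type, with klt fibers, a fiberwise $T$-action and $\Q$-Cartier relative canonical divisor.

Our construction has two parameters: a small rational number $s>0$ and a sufficiently divisible integer $k$. Put
\begin{equation}\label{eq:parameters}
L_s=L-sK_X,\qquad H=kL_s,\qquad c=\frac1{ks},\qquad\text{so that}\qquad L=s(K_X+cH).
\end{equation}
We let $X$ degenerate together with the entire linear system $|H|$, counted with weight $c$. The resulting objects are called \emph{$c$-systems} (Definition \ref{def:system}). A $c$-system is a projective scheme $X_0$ with a linear system whose general member $D$ makes $(X_0,cD)$ slc and $L_0=s(K_{X_0}+cD)$ ample. Their stability is defined in Section \ref{sec:moduli} by means of a log CM line bundle.

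\begin{theorem}\label{thm:main}
Let $(\X,\cL)\to S$ be a family of polarized klt $T$-varieties over a connected seminormal base. Suppose that every fiber is uniformly K-stable relative to $T$. For every sufficiently small rational $s>0$ and every sufficiently divisible $k$, there are a projective scheme $\mathbf M_{s,k}$ and a morphism $S\to\mathbf M_{s,k}$ with dense image, with the following properties.
\begin{enumerate}[\rm(i)]
\item The closed points of $\mathbf M_{s,k}$ correspond bijectively to the equivalence classes of polystable $c$-systems that are limits of the fibers.
\item Every fiber is stable. Two fibers have the same image if and only if the associated $(X,H)$ are $T$-equivariantly isomorphic.
\item A family pulled back from $S$ to a punctured curve has, after finite base change, a flat $\Q$-polarized filling whose special fiber is a polystable $c$-system. This special fiber is unique up to equivalence.
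\item The log CM line bundle descends to an ample $\Q$-line bundle on $\mathbf M_{s,k}$. A filling minimizes the log CM degree if and only if its special fiber is semistable.
\end{enumerate}
\end{theorem}

Fix the characters of the $T$-modules $H^0(X,jL)$ for $j\gg0$. Let $M$ be the moduli space of polarized $T$-manifolds with these characters that are uniformly K-stable relative to $T$. We give it its seminormal structure. Every extremal manifold with these characters and with maximal torus $T$ belongs to $M$ (Theorem \ref{thm:extremal}). For trivial $T$, it follows from \cite{Tru26} that $M$ is the Fujiki--Schumacher space of cscK manifolds with finite automorphism group.

\begin{corollary}\label{cor:main}
The space $M$ is a dense Zariski open subset of a projective scheme $\overline M$, finite over a finite disjoint union of spaces $\mathbf M_{s,k}$. In particular, every boundary point of $\overline M$ is represented by a polarized slc pair $(X_0,cD;L_0)$, where $(X_0,L_0)$ is a flat limit of manifolds in $M$.
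\end{corollary}

No assumption is made on $K_X$, and one choice of $(s,k)$ serves all of $M$. We stress that this is not the K-moduli conjecture in its literal form. The compactification depends on $(s,k)$, and we do not claim that its boundary points are K-semistable.

\subsection{Strategy of the proof}

A linear system parametrized by a projective space $P$ is the same as its universal member in $X\times P$. After adding a fixed hypersurface of $P$, this turns $c$-systems into stable pairs. We obtain a projective parameter space with an action of a special linear group and an ample CM line bundle, and we take a GIT quotient of it.

The main point is to prove that K-stable varieties are GIT stable. A one-parameter subgroup gives a filtration of $H^0(X,H)$, and its limit gives a log canonical test configuration of $(X,L)$. We show that the Hilbert--Mumford weight is bounded below by the Donaldson--Futaki invariant of this test configuration, up to a small error. The part of the error caused by singularities is absorbed by the entropy. A reverse estimate then makes the parameters uniform over the base.

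The functional behind the weight is a finite-dimensional variant of the $K^\beta$-energy of Darvas--Zhang \cite{DZ25,DZ26}; see also \cite{Pap26}. The test configuration is a variant of an envelope introduced by Xia \cite{Xia23}. Our use of Okounkov bodies and multiplier ideals follows the ideas of Blum--Jonsson \cite{BlJ20} and Blum--Liu \cite{BL22}. Weighted linear systems appear as moduli data, on Fano varieties, in work of Abban--Hattori \cite{AH26}.

\subsection{Structure of the paper}

Section \ref{sec:prelim} states the results that we quote. Section \ref{sec:moduli} constructs the quotient and computes its weights. Section \ref{sec:stability} compares these weights with K-stability, and Section \ref{sec:main} deduces the main results.

\section{Preliminaries}\label{sec:prelim}

\subsection{Stable pairs}

A \emph{stable pair} is a projective slc pair $(Z,\sum a_iD_i)$ with ample log canonical divisor. We regard the Weil divisors $D_i$ as marked. A flat family of pairs over a smooth curve is \emph{stable} if its log canonical divisor is relatively ample and the pair remains slc after adding any fiber.

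\begin{theorem}[{\cite[Chapter 8]{Kol23}, \cite{PX17}}]\label{thm:ksba}
Stable pairs of fixed dimension, volume and rational coefficients have a projective coarse moduli space. It carries an ample $\Q$-line bundle $\lambda_{\mathrm{CM}}$, whose pullback to the base of a family is the top Deligne self-pairing of the relative log canonical divisor.
\end{theorem}

\subsection{Test configurations as functions}

We follow \cite{BHJ17,BJ22,BJ23}. Let $X$ be klt and let $L$ be an ample $\Q$-line bundle. The letter $v$ denotes a divisorial valuation, possibly trivial, and $A_X(v)$ is its log discrepancy. Let $\FS(L)$ be the set of functions
\[
\phi(v)=\max_i\{\lambda_i-v(\sigma_i)/j\},
\]
where $\lambda_i\in\Q$ and the sections $\sigma_i\in H^0(X,jL)$ have no common zero. These functions correspond to normal ample test configurations, and they attain their supremum at the trivial valuation.

The energy of such a test configuration is $E_L(\phi)=\bar\cL^{n+1}/((n+1)L^n)$. Put
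\[
R_j^\lambda(\phi)=\{\sigma\in H^0(X,jL)\mid v(\sigma)+j\phi(v)\geq j\lambda\text{ for all }v\},
\]
and $\vol_\lambda(\phi)=\lim_j\dim R_j^\lambda(\phi)/h^0(jL)$. If $\sup\phi=0$, then
\begin{equation}\label{eq:energy}
E_L(\phi)=-\int_{-\infty}^0(1-\vol_\lambda(\phi))\,d\lambda.
\end{equation}

For a finitely supported probability measure $\mu$ on valuations, set
\[
\Ent(\mu)=\int A_X\,d\mu,\qquad
\|\mu\|_L=\sup_{\phi\in\FS(L)}\Big(E_L(\phi)-\int\phi\,d\mu\Big).
\]
If $\sup\phi=0$ and $\tau\in(0,1]$ is rational, Ding's inequality says that $E_L(\tau\phi)\geq\tau^{1+1/n}E_L(\phi)$. Therefore
\begin{equation}\label{eq:ding}
\int\phi\,d\mu\geq\tau^{1/n}E_L(\phi)-\tau^{-1}\|\mu\|_L.
\end{equation}

The Monge--Amp\`ere measure $\mu=\MA(\psi)$ of $\psi\in\FS(L)$ is supported on the valuations given by the components of the central fiber. The function $\psi$ attains the supremum defining $\|\mu\|_L$. We write $\|\psi\|=\|\mu\|_L$ and $\Ent(\psi)=\Ent(\mu)$. Then $\|\psi\|$ is the minimum norm, and it is comparable to $\sup\psi-E_L(\psi)$ up to dimensional constants. We denote by $\mathrm M(\psi)$ the non-Archimedean Mabuchi functional, which is the Donaldson--Futaki invariant when the central fiber is reduced.

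\begin{theorem}[{\cite[Sections 2 and 4]{BJ23}}]\label{thm:derivative}
Suppose that $CL\pm K_X$ are ample, and let $\mu=\MA(\psi)$. Then $\mathrm M(\psi)-\Ent(\psi)=O(\|\psi\|)$, and for small $s>0$,
\[
\Ent(\mu)+s^{-1}\big(\|\mu\|_L-\|\mu\|_{L_s}\big)=\mathrm M(\psi)+O(s^\alpha\|\psi\|).
\]
Here $\alpha>0$ depends only on $n$, and the other constants depend only on $n$ and $C$.
\end{theorem}

\begin{lemma}\label{lem:holder}
Let $\phi,\psi\in\FS(L)$ have supremum zero, and let $\mu=\MA(\psi)$. If $E_L(\phi)-\int\phi\,d\mu\geq(1-\epsilon)\|\psi\|$ with $0<\epsilon\leq1$, then $\int|\phi-\psi|\,d\mu\leq C_n\epsilon^{\alpha_n}\|\psi\|$, for positive dimensional constants $C_n,\alpha_n$.
\end{lemma}

\begin{proof}
We use the estimates of \cite[Sections 3 and 7]{BJ22} for the quasi-metric $I$. The hypothesis gives $I(\phi,\psi)\leq(n+1)\epsilon\|\psi\|$. The function $u=\max(\phi,\psi)$ satisfies $I(u,\phi)+I(u,\psi)=I(\phi,\psi)$, so all three functions have energy $O(\|\psi\|)$. The H\"older estimate for Monge--Amp\`ere integrals now bounds the integrals of $u-\phi$ and $u-\psi$ against $\mu-\MA(0)$ by $O(\epsilon^{\alpha_n}\|\psi\|)$. Both functions vanish at the trivial valuation, which supports $\MA(0)$, and their sum is $|\phi-\psi|$.
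\end{proof}

\subsection{Relative K-stability}

Let $(X,L)$ be a polarized klt $T$-variety. The normalized weights $\chi/j$ of $H^0(X,jL)$ have a limit distribution on the moment polytope. Denote its barycenter by $\bar\chi=\bar\chi(L)$ and its covariance by $\Cov$. The latter is positive definite.

For an affine function $g$ and an invariant subspace $W\subset H^0(X,jL)$, put $\dim_gW=\sum_\chi g(\chi/j)\dim W_\chi$. For invariant $\phi\in\FS(L)$ with $\sup\phi=0$, set
\begin{equation}\label{eq:weighted}
E_g(\phi)=-\int_{-\infty}^0\Big(g(\bar\chi)-\lim_j\frac{\dim_gR_j^\lambda(\phi)}{h^0(jL)}\Big)d\lambda.
\end{equation}
This is increasing in $\phi$ if $g\geq0$ on the polytope. Define the \emph{moment} $m(\phi)$ by $\langle m(\phi),\xi\rangle=E_{\langle\,\cdot\,-\bar\chi,\xi\rangle}(\phi-\sup\phi)$. It records the inner products of $\phi$ with one-parameter subgroups of $T$, and $m(\phi)=O(\|\phi\|)$.

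Twisting by a rational one-parameter subgroup $\xi$ of $T$ has the following effect:
\begin{gather*}
E_L(\psi_\xi)=E_L(\psi)+\langle\bar\chi,\xi\rangle,\qquad m(\psi_\xi)=m(\psi)+\Cov\xi,\\
\mathrm M(\psi_\xi)=\mathrm M(\psi)+\Fut(\xi),\qquad
\Fut(\xi)=\frac d{dt}\Big|_{t=0}\langle\bar\chi(L+tK_X),\xi\rangle.
\end{gather*}
The last identity is the intersection formula for $\mathrm M$, applied to a product configuration. Define $\zeta$ by $\langle\Cov\xi,\zeta\rangle=\Fut(\xi)$, and put
\[
\mathrm M_T(\psi)=\mathrm M(\psi)-\langle m(\psi),\zeta\rangle,\qquad
\|\psi\|_T=\inf_\xi\|\psi_\xi\|.
\]
Both are invariant under twisting.

\begin{definition}
We call $(X,L)$ \emph{$\delta$-stable} if $\mathrm M_T(\psi)\geq\delta\|\psi\|_T$ for all invariant $\psi\in\FS(L)$. It is \emph{uniformly K-stable relative to $T$} if it is $\delta$-stable for some $\delta>0$.
\end{definition}

\begin{theorem}[{\cite{BDL20,BHJ19,He19,His16}; see also \cite{BJ25}}]\label{thm:extremal}
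An extremal polarized manifold is uniformly K-stable relative to a maximal torus.
\end{theorem}

\section{Moduli of linear systems}\label{sec:moduli}

\subsection{Stable reduction}

Fix a vector space $V$ of dimension $N\geq2$ and a rational number $c\in(0,\frac12)$. Let $P$ be the space of lines in $V$, and let $G=\mathrm{SL}(V)$.

\begin{definition}\label{def:system}
A \emph{$c$-system} is a connected demi-normal projective scheme $X$ of dimension $n$, with an effective Weil divisor $\D\subset X\times P$, such that:
\begin{enumerate}[(i)]
\item over the smooth locus of $X$, the divisor $\D$ is cut out by a section of $H\boxtimes\cO_P(1)$, for some line bundle $H$;
\item the pair $(X\times P,c\D)$ is slc;
\item $K_X+c\D_y$ is ample for general $y\in P$.
\end{enumerate}
An isomorphism of $c$-systems is an isomorphism $X\to X'$ carrying $\D$ to $\D'$.
\end{definition}

The divisors $\D_y$ form a linear system, possibly with base points. The group $G$ acts on $c$-systems through $P$.

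Fix a smooth hypersurface $B\subset P$ of degree greater than $2N$, preserved by no nontrivial automorphism of $P$. Put $b=c-N+\frac12\deg B>0$. To a $c$-system we attach the marked pair
\begin{equation}\label{eq:pair}
\big(X\times P,\ c\D+\tfrac12X\times B\big).
\end{equation}
This pair determines the $c$-system. Indeed, the linear system $|X\times B|$ recovers the projection to $P$, so an isomorphism between two such pairs covers the identity of $P$. It is therefore given by a morphism $P\to\mathrm{Isom}(X,X')$. This morphism is constant, since an algebraic group contains no complete rational curve.

\begin{lemma}\label{lem:reduction}
Let $(C,0)$ be a smooth pointed curve and let $\X^\circ\to C\setminus0$ be a family of klt varieties. Let $V\otimes\cO\to\cH^\circ$ be a surjection onto a line bundle such that $K_{\X^\circ}+c\cH^\circ$ is relatively ample. After a finite base change and shrinking $C$, the family and its universal divisor extend to $(\X,\D)$ such that
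\[
(\X\times P,\ c\D+\tfrac12\X\times B)\to C
\]
is stable and $(\X_0,\D_0)$ is a $c$-system. The same holds for $(\X,g\D)$, for any morphism $g:C\to G$.
\end{lemma}

\begin{proof}
Choose a log resolution $\Y$ of a projective extension of $\X^\circ$ and its central fiber, on which the map to $P^\vee$ is a morphism. Let $\cH_\Y$ be the pullback of $\cO(1)$, and let $\D_\Y\subset\Y\times P$ be the universal divisor. Let $\Theta$ be the sum of the horizontal exceptional divisors, with a rational coefficient less than $1$. We take this coefficient so close to $1$ that, over $C\setminus0$, the divisor $K_\Y+\Theta$ is the pullback of $K_{\X^\circ}$ plus an effective exceptional divisor.

Over each point of $\Y$, the divisor $c\D_\Y+\frac12\Y\times B$ restricts to a divisor on $P$ of multiplicity less than $1$ everywhere. Inversion of adjunction along coordinate hyperplanes of $\Y$ shows that
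\begin{equation}\label{eq:lc}
\big(\Y\times P,\ (\Theta+\Y_{0,\mathrm{red}})\times P+c\D_\Y+\tfrac12\Y\times B\big)
\end{equation}
is log canonical. Make a base change and normalize so that $\Y_0$ becomes reduced. This is crepant for \eqref{eq:lc}, which therefore remains log canonical.

For a general member $D$ of the linear system, $(\Y,\Theta+cD)$ is klt and of log general type over $C$. By \cite{BCHM} it has a relative canonical model $(\X,\cL')$, and this model extends $(\X^\circ,K_{\X^\circ/C}+c\cH^\circ)$.

The log canonical divisor of \eqref{eq:lc} is $\Q$-linearly equivalent over $C$ to $(K_\Y+\Theta+c\cH_\Y)\boxtimes\cO(b)$. Its canonical model is thus $\X\times P$. Let $\D$ be the pushforward of $\D_\Y$. The divisor $\Theta$ is contracted, and the pushforward of \eqref{eq:lc} is log canonical, so the family is stable.

Over the smooth locus of $\X$, the divisor $\D$ is cut out by a section of $\cH\boxtimes\cO(1)$, where $\cH$ is the pushforward of $\cH_\Y$. This locus contains the smooth locus of $\X_0$. Hence $(\X_0,\D_0)$ is a $c$-system. Finally, acting by $g$ changes none of $\Y$, $\cH_\Y$ and $\X$.
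\end{proof}

If a torus acts on the data, we choose $\Y$ equivariantly, and the action extends to $\X$.

\subsection{The quotient}

Let $(\X,\cL)\to S$ be a family of polarized klt $T$-varieties, with $S$ connected and seminormal. Choose $s$ and $k$ so that, in \eqref{eq:parameters}, we have $c<\frac12$ and $H$ is relatively very ample without higher cohomology. Let $V$ be the $T$-module $H^0(X,H)$, whose isomorphism class does not depend on the fiber.

Let $U\to S$ be the bundle of isomorphisms $V\simeq H^0(X,H)$ up to scale. The pairs \eqref{eq:pair} form a stable family over $U$. Let $Q$ be the seminormalization of the closure of the image of $U$ in the moduli space of Theorem \ref{thm:ksba}, and let $q:U\to Q$ be the induced morphism. Then $Q$ is projective, and $\lambda_{\mathrm{CM}}$ is ample on it.

\begin{proposition}\label{prop:action}
The closed points of $Q$ are pairwise non-isomorphic $c$-systems. The action of $G$ on $c$-systems defines an algebraic action on $Q$.
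\end{proposition}

\begin{proof}
Every point of $Q$ is the limit of a punctured curve in $U$, so Lemma \ref{lem:reduction} gives the first claim. Let $\Gamma\subset G\times Q\times Q$ be the closure of the set of points $(g,q(u),q(gu))$. By the last assertion of that lemma, each point of $\Gamma$ has the form $(g,x,gx)$. So $\Gamma\to G\times Q$ is proper and bijective. It is an isomorphism because $G\times Q$ is seminormal.
\end{proof}

Since $G$ is semisimple, a multiple of $\lambda_{\mathrm{CM}}$ has a unique $G$-linearization \cite{Bri15}.

We take the quotient relative to $T$, as in \cite{Sze07}. Let $U_T\subset U$ consist of the equivariant isomorphisms, and let $Q_T$ be the closure of $q(U_T)$. The centralizer $Z$ of $T$ in $\mathrm{GL}(V)$ acts on $Q_T$, with $T$ and the scalars acting trivially. Two points are \emph{equivalent} if they lie in the same $Z$-orbit.

Let $G_T\subset Z$ be the connected subgroup whose Lie algebra is the orthogonal complement, for the trace form, of $\mathrm{Lie}(T)$ and the scalars. It is a reductive subgroup of $G$, and it has the same orbits on $Q_T$ as $Z$. Define
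\[
\mathbf M_{s,k}=Q_T/\!\!/_{\lambda_{\mathrm{CM}}}G_T.
\]
\emph{Stability}, \emph{semistability} and \emph{polystability} of $c$-systems refer to this quotient.

\subsection{The weight formula}

Fix a fiber $(X,L)$. Let $F$ be a $T$-invariant filtration of $H^0(X,kL_s)$ with rational jumping numbers $k\lambda_i$. Choose an adapted basis $\sigma_i$ of eigenvectors, of weights $\chi_i$. Put
\[
\phi_F(v)=\max_i\{\lambda_i-v(\sigma_i)/k\},\qquad
\bar\lambda(F)=\frac1N\sum_i\lambda_i,\qquad
J(F)=\max_i\lambda_i-\bar\lambda(F).
\]
For invariant $\psi\in\FS(L)$ with $\mu=\MA(\psi)$, define
\begin{equation}\label{eq:w}
w(F,\psi)=\Ent(\psi)+\frac1s\Big(\|\psi\|+\int\phi_F\,d\mu-\bar\lambda(F)\Big).
\end{equation}
This is unchanged by adding a constant to $\psi$, or to all the $\lambda_i$.

\begin{proposition}\label{prop:weight}
The minimum $w(F)=\min_\psi w(F,\psi)$ is attained at a function $\psi_F$, whose formation commutes with twisting. If $F$ comes from the one-parameter subgroup $\rho(t)\sigma_i=t^{k\lambda_i}\sigma_i$ of $G$, then the Hilbert--Mumford weight of $\rho$ is a fixed positive multiple of $w(F)$.
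\end{proposition}

\begin{proof}
Scaling $F$ corresponds to base change, so we may clear denominators. Apply Lemma \ref{lem:reduction} equivariantly to $X\times\C^*$, with the sections $t^{-k\lambda_i}\sigma_i$. After scaling again, it produces a normal ample test configuration $(\X,s\cL')$ of $(X,L)$. Let $\psi_F$ be its function. Twisting $F$ changes only the $\C^*$-action on $\X$, and so twists $\psi_F$.

Let $\Y'$ be a smooth equivariant model dominating $\Y$, $\X$ and $X\times\C$. Consider
\[
s\big(K_{\Y'/\C}+\Y'_{0,\mathrm{red}}-\Y'_0+c\cH_\Y-\cL'\big),
\]
with pullbacks omitted. Let $E$ be a component of $\Y'_0$, of multiplicity $b_E$ and with associated valuation $v_E$. By \cite[Section 4]{BHJ17}, the coefficient of $E$ in this divisor is $b_E(sA_X+\phi_F-\psi_F)(v_E)$. It is nonnegative, since $(\Y,\Theta+\Y_0)$ is log canonical and $\X$ is the canonical model. It vanishes if $E$ is a component of $\X_0$. Hence
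\[
\psi_F\leq\phi_F+sA_X,\qquad\text{with equality on the support of }\MA(\psi_F).
\]
For $\mu=\MA(\psi)$ we deduce
\[
E_L(\psi_F)\leq\|\psi\|+\int\psi_F\,d\mu\leq s\,w(F,\psi)+\bar\lambda(F),
\]
with equalities when $\psi=\psi_F$. Thus $w(F)=s^{-1}(E_L(\psi_F)-\bar\lambda(F))$.

Let $x\in Q$ be the point given by $X$. The pullback of $\lambda_{\mathrm{CM}}$ under the orbit map $G\to Q$ has two trivializations. One comes from the linearization. The other comes from the fact that the underlying polarized family is constant. They agree up to a scalar, because units on $G$ are constant.

The Hilbert--Mumford weight, with the sign for which stable points have positive weights, is therefore the order of vanishing at $t=0$ of the constant trivialization along $\rho(t)x$. This order is
\[
(\bar\cL'\boxtimes\cO(b))^{n+N}=\binom{n+N}{n+1}b^{N-1}\bar\cL'^{\,n+1},
\]
a fixed positive multiple of $E_L(\psi_F)$. Finally, $\bar\lambda(F)=0$ since $\rho$ has determinant one.
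\end{proof}

We also need the relative weight. The twist $F_\xi$ replaces $\lambda_i$ by $\lambda_i+\langle\chi_i/k,\xi\rangle$. Let $\bar\chi_k$ and $\Cov_k$ be the mean and covariance of the $\chi_i/k$. We can write
\[
s\,w(F,\psi)=E_L(\psi)-\bar\lambda(F)+\int(\phi_F+sA_X-\psi)\,\MA(\psi).
\]
The integral is the degree of a vertical divisor on a common model, and is unchanged when $F$ and $\psi$ are twisted together. Therefore
\begin{equation}\label{eq:twist}
w(F_\xi,\psi_\xi)=w(F,\psi)+f_k(\xi),\qquad f_k(\xi)=s^{-1}\langle\bar\chi-\bar\chi_k,\xi\rangle.
\end{equation}
Define $\zeta_k$ by $\langle\Cov_k\xi,\zeta_k\rangle=f_k(\xi)$, and put
\begin{gather*}
m(F)=\frac1N\sum_i\lambda_i\Big(\frac{\chi_i}k-\bar\chi_k\Big),\\
w_T(F)=w(F)-\langle m(F),\zeta_k\rangle,\qquad J_T(F)=\inf_\xi J(F_\xi).
\end{gather*}
Then $w_T$ and $J_T$ are invariant under twisting. Up to twisting, shifting and scaling, every $F$ comes from a one-parameter subgroup of $G_T$. For a nontrivial such subgroup, $w_T(F)=w(F)$ and $J_T(F)>0$.

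\section{Stability of uniformly K-stable varieties}\label{sec:stability}

We keep a family as in Section \ref{sec:moduli}, with no stability assumption. All filtrations and functions $\psi$ are $T$-invariant. The goal of this section is the following comparison.

\begin{theorem}\label{thm:comparison}
There is $\kappa\in(0,1)$, depending only on the family, with the following property. Given $\delta\in(0,1)$, for $s$ sufficiently small and $k$ sufficiently divisible, every fiber satisfies:
\begin{enumerate}[\rm(i)]
\item if it is $\delta$-stable, then $w_T(F)\geq\kappa\delta J_T(F)$ for all $F$;
\item if $w_T(F)\geq\delta J_T(F)$ for all $F$, then it is $\kappa\delta$-stable.
\end{enumerate}
\end{theorem}

All constants below are independent of the fiber, of $F$ and of $\psi$. The required divisibility of $k$ may depend on $s$. We write $o(1)$ for a quantity that is uniformly as small as we wish when $s$ is sufficiently small and $k$ is then sufficiently divisible. For instance, $\bar\chi_k\to\bar\chi(L_s)$ as $k\to\infty$, so
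\begin{equation}\label{eq:zeta}
f_k=\Fut+o(1),\qquad\zeta_k=\zeta+o(1).
\end{equation}

\subsection{Three estimates for linear series}

Write $V_j=H^0(X,jL_s)$ and $N_j=\dim V_j$. By stratifying $S$, we choose equivariant log resolutions $\pi:Y\to X$ of the fibers, with very ample bundles $\cO_Y(1)$, in finitely many families. There are then positive rational constants $a$ and $C_0$, independent of small $s$, such that
\[
A_X\geq aA_Y,\qquad\pi^*L_s\cdot\cO_Y(1)^{n-1}\leq C_0.
\]
In particular, a nonzero element of $V_j$ has multiplicity at most $C_0j$ at each point of $Y$. For rational $\eta>0$, put
\[
\theta(\eta)=\tfrac12\min(1,a\eta/C_0)^n.
\]
It will matter that $\theta(\eta)$ does not depend on $s$.

\begin{lemma}\label{lem:skoda}
Fix $s$ and $\eta$, and let $k$ be sufficiently divisible. If $W\subset V_k$ has codimension less than $\theta(\eta)N_k$, then for each $v$ there is $\sigma\in W$ with $v(\sigma)\leq\eta kA_X(v)$.
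\end{lemma}

\begin{proof}
Suppose not, and let $y\in Y$ be a closed point of the center of $v$. Since $v(\sigma)\leq\mult_y(\sigma)A_Y(v)$, every element of $W$ has multiplicity greater than $a\eta k$ at $y$.

Fix $r$ with $rL_s$ very ample, and let $j$ be the largest multiple of $r$ not exceeding $k\min(1,a\eta/C_0)$. Choose $\sigma_0\in V_{k-j}$ not vanishing at $\pi(y)$. Then $\sigma_0V_j\cap W=0$. This is a contradiction, because $N_j/N_k\to2\theta(\eta)$.
\end{proof}

Call an affine function $g$ a \emph{weight} if $0\leq g\leq2$ on a fixed neighborhood of the moment polytope.

\begin{lemma}\label{lem:okounkov}
Fix $s$ and $\epsilon>0$, and let $k$ be sufficiently divisible. For every invariant $W\subset V_k$ and every weight $g$,
\[
\liminf_{j\to\infty}\frac{\dim_gW^j}{N_{jk}}\geq\frac{\dim_gW}{N_k}-\epsilon,
\]
where $W^j$ is the image of $\mathrm{Sym}^jW$ in $V_{jk}$.
\end{lemma}

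\begin{proof}
Choose a $T$-fixed point of $Y$, with local coordinates that are eigenfunctions. Let $\nu(\sigma)$ be the lowest exponent of $\sigma$ in the graded lexicographic order. The set $\Gamma=\nu(W\setminus0)\subset[0,C_0k]^n$ has $\dim W$ elements. The normalized weight of an eigensection is an affine function of $\nu/k$, with bounded coefficients. We may thus regard $g$ as a function of $\nu/k$.

We may assume that $|\Gamma|\geq\epsilon N_k/2$. By the pigeonhole principle, in each coordinate direction there is a line containing two points of $\Gamma$ at distance $O_\epsilon(1)$. The lattice generated by $\Gamma-\Gamma$ therefore has finite index $\iota$ in $\mathbb Z^n$, and a fundamental domain of diameter $O_\epsilon(1)$. If $\Sigma$ is the convex hull of $\Gamma/k$, comparison with a Riemann sum gives
\[
\dim_gW\leq\frac{k^n}\iota\int_\Sigma g+O_\epsilon(k^{n-1}).
\]

By Khovanskii's theorem \cite{Kho92}, the $j$-fold sum of $\Gamma$ contains all but $o(j^n)$ of the points of $jk\Sigma$ in the corresponding coset of this lattice. This sum lies in $\nu(W^j\setminus0)$. Hence $\liminf_j j^{-n}\dim_gW^j\geq\iota^{-1}k^n\int_\Sigma g$, and the lemma follows.
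\end{proof}

\begin{lemma}\label{lem:fujita}
Fix $s$ and $\epsilon,\eta\in(0,1)$, and let $k$ be sufficiently divisible. For every $\phi\in\FS(L_s)$ with $\sup\phi=0$ and every $\lambda<0$, the space
\[
\{\sigma\in V_k\mid v(\sigma)+k(1-\epsilon)\phi(v)+k\eta A_X(v)\geq k\lambda\text{ for all }v\}
\]
has dimension at least $(\vol_\lambda(\phi)-(n+1)\epsilon)N_k$.
\end{lemma}

\begin{proof}
Let $K'=K_Y+\cO_Y(n+2)$, which is globally generated. Choose $p_0$ such that $p_0\pi^*L_s-K'$ has a nonzero section $u$ on every fiber. Then choose a sufficiently divisible $p$ such that $r=p+p_0$ satisfies $p/r\geq1-\epsilon$ and $1/(ar)\leq\eta$.

Let $\mathfrak j$ be the asymptotic multiplier ideal on $Y$ of $R^\lambda_\bullet(\phi)$, with exponent $p$. We use three standard properties \cite[Chapter 11]{Laz04}:
\begin{itemize}
\item $v(\mathfrak j)\geq p\max(\lambda-\phi(v),0)-A_Y(v)$;
\item the base ideal of $R^\lambda_{pj}(\phi)$ is contained in $\mathfrak j^j$;
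\item $\cO(p\pi^*L_s+K'-\cO_Y(1))\otimes\mathfrak j$ is globally generated.
\end{itemize}
Put $W=u\cdot H^0(Y,\cO(p\pi^*L_s+K')\otimes\mathfrak j)\subset V_r$. By the first property, $W^j$ lies in the space of the statement when $k=rj$.

By the third property, $W$ defines a birational map. The degree $d$ of its image is the volume of the free part of $p\pi^*L_s+K'$ on a resolution of $\mathfrak j$. The second property gives
\[
p^n\vol_\lambda(\phi)L_s^n\leq d\leq r^nL_s^n.
\]
Projecting the image birationally onto a hypersurface of degree $d$ shows that $\dim W^j\geq d(j-d)^n/n!$ for $j\geq d$. Since $d$ is bounded independently of $\phi$ and $\lambda$, we obtain $\dim W^j/N_{rj}\geq(1-\epsilon)^n\vol_\lambda(\phi)-\epsilon$ for $j$ uniformly large.
\end{proof}

\subsection{The weight and the Mabuchi functional}

A few very negative jumping numbers can affect the energy of $\phi_F$ much more than they affect $\bar\lambda(F)$. We remove them at a small cost in log discrepancy.

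\begin{lemma}\label{lem:truncation}
Fix $s$ and $\eta$, and let $k$ be sufficiently divisible. Suppose that $\max_i\lambda_i=0$. Put $t=2J(F)/\theta(\eta)$ and $\phi'=\max(\phi_F,-t)$. Then
\[
-t\leq\phi'\leq\phi_F+\eta A_X,\qquad E_{L_s}(\phi')\geq-(1+\eta)J(F).
\]
\end{lemma}

\begin{proof}
At most $\theta(\eta)N_k/2$ of the $\lambda_i$ are less than $-t$. Lemma \ref{lem:skoda} therefore gives $\phi_F\geq-t-\eta A_X$, which proves the first assertion.

The space $R^\lambda_{jk}(\phi')$ contains $(F^{k\lambda}V_k)^j$, and equals $V_{jk}$ for $\lambda\leq-t$. By \eqref{eq:energy} and Lemma \ref{lem:okounkov}, we get $E_{L_s}(\phi')\geq-J(F)-\epsilon t$. Take $\epsilon=\eta\theta(\eta)/2$.
\end{proof}

\begin{proposition}\label{prop:lower}
Fix a rational $\eta_0>0$. For $s$ small and $k$ sufficiently divisible, all $F$ and $\psi$ satisfy
\begin{align}
w(F,\psi)&\geq\mathrm M(\psi)-o(1)\big(\Ent(\psi)+\|\psi\|\big),\label{eq:a}\\
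J(F)&\leq2s\,w(F,\psi)+4^{n+1}\|\psi\|,\label{eq:b}\\
\|\psi\|&\leq s\,w(F,\psi)+\eta_0\Ent(\psi)+2J(F)/\theta(\eta_0).\label{eq:c}
\end{align}
\end{proposition}

\begin{proof}
Normalize $\max_i\lambda_i=0$, so that $\bar\lambda(F)=-J(F)$. Let $\mu=\MA(\psi)$. Lemma \ref{lem:truncation} with $\eta=s^2$, combined with \eqref{eq:ding}, gives
\[
\int\phi_F\,d\mu\geq-\tau^{1/n}(1+s^2)J(F)-\tau^{-1}\|\mu\|_{L_s}-s^2\Ent(\mu).
\]
Taking $\tau=(1+s^2)^{-n}$ yields
\[
w(F,\psi)\geq(1-s)\Ent(\mu)+s^{-1}\big(\|\mu\|_L-(1+s^2)^n\|\mu\|_{L_s}\big).
\]
Theorem \ref{thm:derivative} now gives \eqref{eq:a}. Taking $\tau=4^{-n}$ and using $\|\mu\|_{L_s}\leq2\|\psi\|$ gives \eqref{eq:b}. For \eqref{eq:c}, insert the bound $\phi_F\geq-2J(F)/\theta(\eta_0)-\eta_0A_X$ into \eqref{eq:w}.
\end{proof}

\begin{proposition}\label{prop:upper}
For every $\psi$ there is a filtration $F$ with
\[
w(F,\psi)\leq\mathrm M(\psi)+o(1)\big(\Ent(\psi)+\|\psi\|\big).
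\]
\end{proposition}

\begin{proof}
We may assume that $\|\psi\|>0$. Let $\mu=\MA(\psi)$, and choose $\phi\in\FS(L_s)$ with
\[
E_{L_s}(\phi)-\int\phi\,d\mu\geq(1-s^2)\|\mu\|_{L_s}.
\]
We may take $\phi$ invariant. Indeed, for divisible $j$, the filtration of $V_j$ given by $\sigma\mapsto\min_{v\in\operatorname{supp}\mu}(v(\sigma)+j\phi(v))$ is invariant. Its function dominates $\phi$ and agrees with it on the support of $\mu$.

Normalize $\sup\phi=0$ and put $e=-E_{L_s}(\phi)>0$. By \eqref{eq:ding} with $\tau=2^{-n}$, we have $e\leq2^{n+1}\|\mu\|_{L_s}$. Set
\[
\eta=s^2,\qquad t=2e/\theta(\eta),\qquad\epsilon=\eta\theta(\eta).
\]
Equation \eqref{eq:energy} gives $1-\vol_{-t}(\phi)\leq\theta(\eta)/2$. Applying Lemma \ref{lem:skoda} to $R_j^{-t}(\phi)$ for large $j$, we obtain $\phi\geq-t-\eta A_X$.

Let $F^{k\lambda}V_k$ be the space defined in Lemma \ref{lem:fujita}, now for all real $\lambda$. Its normalized jumping numbers lie in $[-t,0]$. The lemma and the definition give
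\[
\bar\lambda(F)\geq-e-(n+1)\epsilon t,\qquad
\phi_F\leq(1-\epsilon)\phi+\eta A_X\leq\phi+\epsilon t+2\eta A_X.
\]
Since $\epsilon t=2s^2e$, it follows that
\[
\bar\lambda(F)-\int\phi_F\,d\mu\geq\|\mu\|_{L_s}-O(s^2)\big(\Ent(\mu)+\|\psi\|\big).
\]
This persists after a small perturbation making the jumping numbers rational. Now apply Theorem \ref{thm:derivative}.
\end{proof}

\subsection{Comparison of moments}

\begin{lemma}\label{lem:moment}
Fix $\Lambda>0$. If $\Ent(\psi)$ and $w(F,\psi)$ are at most $\Lambda\|\psi\|$, then
\[
m(F)=m(\psi)+o(1)\|\psi\|.
\]
\end{lemma}

\begin{proof}
Normalize $\sup\psi=\max_i\lambda_i=0$, and let $\mu=\MA(\psi)$. By \eqref{eq:b} and \eqref{eq:w},
\begin{equation}\label{eq:nearoptimal}
J(F)=O(\|\psi\|),\qquad\bar\lambda(F)-\int\phi_F\,d\mu\geq(1-s\Lambda)\|\psi\|.
\end{equation}
Fix a small $\eta$, this time independent of $s$, and take $t$ and $\phi'$ from Lemma \ref{lem:truncation}. Then $t=O_\eta(\|\psi\|)$.

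Choose an integer $C$ with $CL+K_X$ ample on all fibers. As $(1+Cs)L=L_s+s(CL+K_X)$, the function $\tilde\phi=\phi'/(1+Cs)$ lies in $\FS(L)$. It satisfies
\begin{equation}\label{eq:tilde}
-t\leq\tilde\phi\leq\phi_F+\eta A_X+o(1)\|\psi\|.
\end{equation}
Multiplication by the $j$-th power of an eigensection of $ks(CL+K_X)$ embeds $(F^{k\lambda}V_k)^j$ into $R^\lambda_{jk(1+Cs)}(\tilde\phi)$, for $\lambda\leq0$. This changes normalized weights and normalized dimensions by $O(s)$. Put $\bar\lambda_g(F)=N^{-1}\sum_ig(\chi_i/k)\lambda_i$. Integrating Lemma \ref{lem:okounkov} over $\lambda\in[-t,0]$ and using \eqref{eq:weighted}, we find that for every weight $g$,
\begin{equation}\label{eq:gbound}
E_g(\tilde\phi)\geq\bar\lambda_g(F)-o(1)\|\psi\|.
\end{equation}

Taking $g=1$, the last three displays give
\[
E_L(\tilde\phi)-\int\tilde\phi\,d\mu\geq(1-\Lambda\eta-o(1))\|\psi\|.
\]
Let $\epsilon>0$. By Lemma \ref{lem:holder}, we may choose $\eta<\epsilon/\Lambda$, and then $s$ and $k$, so that $\int|\tilde\phi-\psi|\,d\mu\leq\epsilon\|\psi\|$. Put $u=\max(\tilde\phi,\psi)$. Since $E_g$ and $E_{2-g}$ are increasing,
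\[
E_g(\tilde\phi)-E_g(\psi)\leq2\big(E_L(u)-E_L(\psi)\big)\leq2\int(u-\psi)\,d\mu\leq2\epsilon\|\psi\|.
\]
With \eqref{eq:gbound}, this gives $\bar\lambda_g(F)\leq E_g(\psi)+3\epsilon\|\psi\|$. On the other hand, \eqref{eq:nearoptimal} and \eqref{eq:tilde} give
\[
E_L(\psi)=\|\psi\|+\int\psi\,d\mu\leq\bar\lambda(F)+3\epsilon\|\psi\|.
\]

Add these two inequalities, with $g=1\pm\langle\,\cdot\,-\bar\chi,\xi\rangle$ and $\xi$ in a fixed small ball. As $\bar\chi_k=\bar\chi+o(1)$, we obtain $|\langle m(F)-m(\psi),\xi\rangle|\leq7\epsilon\|\psi\|$.
\end{proof}

\subsection{Stability results}

\begin{proof}[Proof of Theorem \ref{thm:comparison}]
By Theorem \ref{thm:derivative} and \eqref{eq:zeta}, there is $C_1\geq1$ with
\[
|\mathrm M(\psi)-\Ent(\psi)|,\ |\mathrm M_T(\psi)-\Ent(\psi)|\leq C_1\|\psi\|,\qquad
|w_T(F)-w(F)|\leq C_1J(F).
\]

(i) Let $\gamma>0$. After twisting $F$, we may assume that $\psi=\psi_F$ satisfies $\|\psi\|\leq\|\psi\|_T+\gamma$. Recall that $w(F)=w(F,\psi)$. Put $\Lambda=4^{n+3}C_1$.

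If $w(F)\geq\Lambda\|\psi\|$, then \eqref{eq:b} gives $J(F)\leq w(F)/(2C_1)$ for small $s$. Hence $w_T(F)\geq w(F)/2\geq J(F)$.

Otherwise \eqref{eq:a} gives $\Ent(\psi)=O(\|\psi\|)$, and \eqref{eq:b} gives $J(F)\leq4^{n+2}\|\psi\|$. By \eqref{eq:a}, \eqref{eq:zeta} and Lemma \ref{lem:moment},
\[
w_T(F)\geq\mathrm M_T(\psi)-o(1)\|\psi\|\geq\tfrac\delta2\|\psi\|-\gamma\geq4^{-n-3}\delta J_T(F)-\gamma.
\]
Now let $\gamma\to0$.

(ii) We have $\mathrm M_T(\psi)\geq-C_1\|\psi\|_T$, so we may assume that $\|\psi\|_T>0$. We may also assume that $\mathrm M_T(\psi)\leq\|\psi\|_T$ and, after twisting, that $\|\psi\|\leq2\|\psi\|_T$. Then
\[
\Ent(\psi_\xi)\leq(C_1+1)\|\psi_\xi\|\qquad\text{for all }\xi.
\]
Take $F$ from Proposition \ref{prop:upper}. Since $w(F)\leq w(F,\psi)$, Lemma \ref{lem:moment} gives
\begin{equation}\label{eq:converse}
w_T(F)\leq\mathrm M_T(\psi)+o(1)\|\psi\|_T.
\end{equation}

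It remains to bound $J_T(F)$ from below. From $\Cov\xi=m(\psi_\xi)-m(\psi)$ and $\|\psi\|\leq2\|\psi_\xi\|$, we get $\xi=O(\|\psi_\xi\|)$. By \eqref{eq:twist}, $w(F_\xi,\psi_\xi)$ is therefore at most a fixed multiple of $\|\psi_\xi\|$. Apply \eqref{eq:c} to $(F_\xi,\psi_\xi)$, with a rational $\eta_0\leq1/(4C_1+4)$. For small $s$ it gives $J(F_\xi)\geq\theta(\eta_0)\|\psi_\xi\|/4$.

Thus $J_T(F)\geq\theta(\eta_0)\|\psi\|_T/4$. The hypothesis and \eqref{eq:converse} now give $\mathrm M_T(\psi)\geq\delta\theta(\eta_0)\|\psi\|_T/8$. We take $\kappa=\min(4^{-n-3},\theta(\eta_0)/8)$.
\end{proof}

The next consequence lets us use the same parameters for all fibers.

\begin{corollary}\label{cor:uniform}
The fibers that are uniformly K-stable relative to $T$ form a Zariski open subset of $S$. They are all $\delta$-stable for a single $\delta>0$.
\end{corollary}

\begin{proof}
For fixed $s,k,\delta$, the condition $w_T\geq\delta J_T$ is open. To see this, embed $Q_T$ equivariantly in a projective space, using $\lambda_{\mathrm{CM}}$. For a one-parameter subgroup $\rho$ of a maximal torus of $G_T$, the points violating the corresponding Hilbert--Mumford inequality form a linear subspace. It is a sum of weight spaces of the maximal torus, so only finitely many such subspaces occur. Each is preserved by the parabolic subgroup of $\rho$, so the union of its $G_T$-translates is closed. This proves the claim.

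Let $S_\delta$ be the set of $\delta$-stable fibers. Applying both parts of Theorem \ref{thm:comparison}, we find open sets $O_\delta$ with $S_\delta\subset O_\delta\subset S_{\kappa^2\delta}$. Hence $\bigcup S_\delta=\bigcup O_\delta$ is open. As $S$ is noetherian, finitely many $O_\delta$ cover it.
\end{proof}

\section{Main results}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Corollary \ref{cor:uniform}, all fibers are $\delta$-stable for one $\delta>0$. Choose $s$ and $k$ as in Theorem \ref{thm:comparison}. By Proposition \ref{prop:weight}, every nontrivial one-parameter subgroup of $G_T$ has positive weight at every point of $q(U_T)$. These points are therefore stable \cite[Theorem 2.1]{MFK94}.

The morphism $U_T\to\mathbf M_{s,k}$ is $Z$-invariant, so it descends to $S$, and its image is dense. Points of a GIT quotient are closed semistable orbits, and the quotient separates stable orbits. Together with Proposition \ref{prop:action}, this proves (i) and (ii).

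For (iii), lift the given punctured curve to $x:C\setminus0\to U_T$. By semistable reduction in GIT, after finite base change there is $g:C\setminus0\to G_T$ such that the limit of $q(gx)$ is polystable. Lemma \ref{lem:reduction} realizes this limit as the special fiber of a flat family, polarized by $s\cL'$. Its equivalence class is determined by the limit of the curve in $\mathbf M_{s,k}$.

In (iv), ampleness of the descended line bundle is part of GIT. The fillings being compared are those attached to the curves $gx$, for all $g$ as above, after arbitrary finite base change. The linearization identifies their log CM line bundles over $C\setminus0$. So the difference of their degrees is defined, as in \cite{Fre25}.

We conclude with the argument of \cite{WX14}. Suppose that $q(x)$ has a semistable limit. Choose an invariant section $f$ of $r\lambda_{\mathrm{CM}}$, for some $r>0$, that does not vanish at this limit. Then
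\[
\deg\lambda_{\mathrm{CM}}(gx)-\deg\lambda_{\mathrm{CM}}(x)=r^{-1}\ord_0f(q(gx))\geq0.
\]
Equality implies that the limit of $q(gx)$ is semistable. Conversely, if that limit is semistable, equality holds by symmetry. Since semistable fillings exist by (iii), they are exactly the minimizers.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
By Matsusaka's big theorem, the polarized $T$-manifolds with the given characters occur in a family of finite type. By Corollary \ref{cor:uniform}, those in $M$ form an open subfamily, and one pair $(s,k)$ works for all of them. Only finitely many equivariant Hilbert polynomials of $H$ occur, and we treat them separately.

Let $U'$ be the seminormal scheme parametrizing these $(X,L)$, together with an equivariant embedding $X\subset P^\vee$ by $|H|$. We have $kL=H+ksK_X$, so the embedding leaves finitely many choices for $L$. The relative Picard scheme thus exhibits $U'$ as a separated scheme, quasi-finite over a Hilbert scheme. The induced morphism $U'\to Q_T$ is equivariant and quasi-finite, and its image consists of stable points.

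Let $Q'$ be the relative normalization of $Q_T$ in $U'$. It is finite over $Q_T$. It carries an action of $G_T$, because relative normalization commutes with smooth base change. By Zariski's main theorem, it contains $U'$ as a dense open subset.

Stability is compatible with pullback under finite equivariant morphisms, so $U'$ lies in the stable locus of $Q'$. Therefore $M=U'/G_T$ is a dense open subset of the projective scheme $\overline M=Q'/\!\!/G_T$, which is finite over $\mathbf M_{s,k}$. The description of the boundary follows from Theorem \ref{thm:main}(i) and Lemma \ref{lem:reduction}.
\end{proof}

\end{document}
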